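\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\begin{center}
{\Large $F$-rational Singularities Need Not Be Rational}
\footnote{{\bf AMS Classification 2020:} 13D45; 13A35; 14B05; 14F17.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every prime $p$ we construct an $F$-rational variety $X$ of characteristic $p$ which has a resolution of singularities, and such that
$$R^{d-1}\pi_*\OO_Y\neq 0,\qquad d=\dim X,$$
for every resolution $\pi:Y\to X$. In characteristic two we also give a pseudo-rational isolated singularity with this property in dimension three, the least possible dimension. It follows that Grauert--Riemenschneider vanishing fails over $F$-rational singularities, and that an $F$-rational ring with a resolution may have no resolution given by a Cohen--Macaulay Rees algebra.
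\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A $d$-dimensional local ring $(R,\m)$ of a variety over $k$ is called \emph{$F$-rational} if it is Cohen--Macaulay and the tight closure of zero in $H^d_\m(R)$ vanishes (see \cite{FW,Sm}). This condition on local cohomology is modelled on a geometric one. A normal Cohen--Macaulay variety $X$ has \emph{rational singularities} if $R^i\pi_*\OO_Y=0$ for all $i>0$, where $\pi:Y\to X$ is a resolution, that is, a proper birational morphism from a smooth variety. These sheaves do not depend on the resolution \cite{CR}.

K.~E. Smith \cite{Sm} proved that $F$-rational rings are \emph{pseudo-rational} in the sense of J. Lipman and B. Teissier \cite{LT}. When a resolution exists, this means that $X$ is normal and Cohen--Macaulay and that $\pi_*\omega_Y=\omega_X$. In characteristic zero, pseudo-rational singularities are rational by Grauert--Riemenschneider vanishing, and they are exactly the singularities of $F$-rational type \cite{Ha,MS,Sm}. That vanishing theorem is false in characteristic $p$ (see \cite{HK}), so the following question remains.

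\medskip
\noindent{\bf Question.} Let $X$ be an $F$-rational, or only pseudo-rational, variety over $k$ which has a resolution. Does $X$ have rational singularities?
\medskip

The answer is yes for surfaces \cite{LT}. J. Baudin, T. Kawakami and L. R\"osler \cite{BKR} proved it for Cohen--Macaulay threefolds of klt type, and Baudin \cite{Ba} proved a version for Witt vector cohomology up to torsion. A positive answer in general was asserted in versions of the preprint \cite{Ko}, but later work treats the question as open, and we know of no earlier counterexample. We show that the answer is negative.

\begin{theorem}\label{main}
$\mathrm{(i)}$ For every prime $p$ there is an $F$-rational affine variety $X$ over $k$, of dimension $d=O(\log p)$, which has a resolution and satisfies $R^{d-1}\pi_*\OO_Y\ne0$ for every resolution $\pi:Y\to X$.

\noindent
$\mathrm{(ii)}$ Let $p=2$, and let the cube roots of unity act on
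$$T=k[x,y,z,w]/(w^9+x^6+y^4+y^7+xz^2)$$
by $(x,y,z,w)\mapsto(\lambda^2x,y,\lambda^2z,\lambda w)$. The spectrum $X$ of the ring of invariants is a pseudo-rational threefold with isolated singularities. It has a resolution, and $R^2\pi_*\OO_Y\neq0$ for every resolution.
\end{theorem}

Our starting point was the work of N.~T. Cuong and P.~H. Quy \cite{CQ} on how elements in a high power of an ideal act on local cohomology, although we do not use their splitting theorem. Such elements are the basic tool for constructing Cohen--Macaulay blow-ups and Rees algebras \cite{Ka,Ce}. Theorem \ref{main} shows that this construction cannot always be combined with resolution, even over an $F$-rational ring (Corollary \ref{rees}).

The idea of the proof is as follows. Let $q$ be a power of $p$. The weighted homogeneous polynomial
$$f=(x^{q+1}+y^q)^q+xz^q$$
is singular along a curve. In characteristic zero its transversal singularity would be $\sigma^q+z^q$. In characteristic $p$ the term $z^q$ is absorbed into the $q$-th power, and the worse singularity $\sigma^q-z^{q+1}$ appears. We add to $f$ a Fermat polynomial and a high power of $y$, and take invariants of a finite group. A weighted blow-up of the resulting variety $X$ has a single non-rational point, and this forces $R^{d-1}\pi_*\OO_Y\neq0$. A differential form on $X$ that detected this point would have to come from a polynomial of weighted degree $q^2-q-1$, and no such polynomial exists. The group is chosen so that all its invariant forms lie in the test submodule, which makes $X$ $F$-rational.

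Several ingredients have predecessors. Inseparable curves like $f=0$ underlie M. Raynaud's counterexample to Kodaira vanishing \cite{Ra}. The worsening of a singularity after removing $p$-th powers is familiar from resolution problems \cite{Hau}. Passing to invariants in order to discard unwanted local cohomology is in the spirit of K.-i. Watanabe's examples \cite{W}. Lemma \ref{blow} is a standard computation with filtered blow-ups \cite{TW}, and Lemma \ref{digit} resembles the calculations in \cite{He}.

In Section 2 we construct a family of varieties and prove the non-vanishing for all of them. Theorem \ref{main} is proved in Section 3, and Section 4 contains the applications.

\section{Local cohomology of weighted blow-ups}

We say that a variety has \emph{toric singularities} if it is \'etale locally a quotient of an affine space by a finite diagonalizable group scheme. Such a variety is normal and $F$-rational. We use three known facts.

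\begin{itemize}
\item[(a)] The geometric quotient of a smooth variety by a diagonalizable group acting with finite stabilizers has toric singularities (see \cite{AOV,Be}).
\item[(b)] A variety with toric singularities has a resolution \cite{Be}.
\item[(c)] For two resolutions of the same variety over $k$, the sheaves $R^i\pi_*\OO$ are isomorphic, and so are the sheaves $R^i\pi_*\omega$ \cite{CR}. Comparing \'etale locally with a toric resolution, we see that any resolution $\tau:Y\to Z$ of a variety with toric singularities has $R\tau_*\OO_Y=\OO_Z$ and $\tau_*\omega_Y=\omega_Z$.
\end{itemize}

Let $P=k[u_0,\ldots,u_d]$. The module $H^{d+1}_{(u)}(P)$ has the basis of inverse monomials $1/(u_0^{a_0}\cdots u_d^{a_d})$ with all $a_i\ge1$. For $0\neq h\in(u)$ we have
\begin{equation}\label{inv}
H^d_{(u)}(P/hP)\cong\{\eta\in H^{d+1}_{(u)}(P)\mid h\eta=0\}.
\end{equation}
The Frobenius action on the left corresponds to $\eta\mapsto h^{p-1}F(\eta)$. If $h$ is homogeneous, or is an eigenvector of a diagonal group action, then the class corresponding to $\eta$ has the degree, or the character, of the formal product $h\cdot\eta$.

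\begin{lemma}\label{blow}
Let $Q$ be the local ring of a smooth variety of dimension $d+1\ge4$ at a closed point. Give positive integer weights to a regular system of parameters $u_0,\ldots,u_d$, and let $h$ be a non-zero non-unit with initial form $h^*\in k[u]$. Let $\Delta$ be a finite group of order prime to $p$ acting on $Q$, with $h$ and the $u_i$ as eigenvectors. Put $A=(Q/hQ)^\Delta$, with its weight filtration $\{A_n\}$, and $Z=\Proj\bigoplus_{n\ge0}A_n$. If $H^d_{(u)}(k[u]/(h^*))^\Delta$ has a non-zero element of degree $\ge0$, then $H^{d-1}(Z,\OO_Z)\ne0$.
\end{lemma}

\begin{proof}
The ring $G=\gr A=(k[u]/(h^*))^\Delta$ is Cohen--Macaulay of dimension $d$. Put $E=\Proj G$. For $n\geq 0$ we have exact sequences
$$0\longrightarrow\OO_Z(n+1)\longrightarrow\OO_Z(n)\longrightarrow\OO_E(n)\longrightarrow0,$$
and $H^i(E,\OO_E(n))=H^{i+1}_{G_+}(G)_n$ for $i\ge1$. This group vanishes for $i=d-2$. Also $H^d(Z,-)=0$ on coherent sheaves, since the closed fibre has dimension $d-1$. Thus
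$$0\longrightarrow H^{d-1}(Z,\OO_Z(n+1))\longrightarrow H^{d-1}(Z,\OO_Z(n))\longrightarrow H^d_{G_+}(G)_n\longrightarrow0$$
is exact for every $n\ge0$, and the assertion follows.
\end{proof}

We now define the varieties to be studied. Fix a power $q>1$ of $p$, and set
$$f=x^{q(q+1)}+y^{q^2}+xz^q,\qquad D=q^2(q+1),\qquad \varphi=2q^2+2q-1.$$
Define a degree $\delta$ by
$$\delta(x)=q,\qquad\delta(y)=q+1,\qquad\delta(z)=q^2+q-1.$$
Then $f$ is homogeneous of degree $D$, and $\varphi-\delta(xyz)=q^2-q-1$. This number is smaller than $\delta(z)$ and is not in the semigroup generated by $q$ and $q+1$. Hence
\begin{equation}\label{gap}
\text{no monomial in $x,y,z$ has degree $\varphi-\delta(xyz)$.}
\end{equation}

Choose positive integers $N,L,M$ with $p\nmid NL$, and integers $b_1,\ldots,b_s\in[1,N]$ with $s\ge1$. Put
$$B=b_1+\cdots+b_s,\qquad e=DB-(D-\varphi)N,$$
and assume that
\begin{equation}\label{star}
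(q+1)L=D+Me,\qquad 0<e\le(q-1)N-\frac DM .
\end{equation}
The first equation shows that $p\nmid Me$. Let
$$S=k[x,y,z,w_1,\ldots,w_s],\qquad h=w_1^N+\cdots+w_s^N+f+y^L,\qquad T=S/hS.$$
The partial derivatives of $h$ generate the ideal $(z^q,y^{L-1},w_1^{N-1},\ldots,w_s^{N-1})$. So the origin is the only singular point of $\Spec T$. By Eisenstein's criterion in the variable $w_1$, the ring $T$ is a domain. It is normal of dimension $d=s+2$.

Let $\Gamma$ be the group of all $(\lambda,\zeta_1,\ldots,\zeta_s)\in(k^*)^{s+1}$ such that
$$\zeta_1^N=\cdots=\zeta_s^N=\lambda^D,\qquad \zeta_1^{b_1}\cdots\zeta_s^{b_s}=\lambda^{D-\varphi}.$$
It acts on $x,y,z$ by $\lambda^{\delta(x)},\lambda^{\delta(y)},\lambda^{\delta(z)}$ and on $w_i$ by $\zeta_i$. We extend $\delta$ to $S$ by $\delta(w_i)=0$. A monomial $\mu$ is called \emph{admissible} if $\Gamma$ acts on $\mu\,xyz\,w_1\cdots w_s$ by $\lambda^D$. We write $m_i-1$ for the exponent of $w_i$ in $\mu$.

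\begin{lemma}\label{adm}
The order of $\Gamma$ is finite and prime to $p$, and $\Gamma$ acts on $h$ by $\lambda^D$. For each admissible monomial $\mu$ there is an integer $n$ such that
\begin{equation}\label{level}
m_i\equiv nb_i\pmod N\quad\text{for all }i,\qquad N\big(\delta(\mu\,xyz)-D\big)+D\sum_i m_i=ne.
\end{equation}
\end{lemma}

\begin{proof}
The equations of $\Gamma$ correspond to the lattice $\Lambda\subset\mathbb Z\times\mathbb Z^s$ spanned by $(\varphi-D,b)$ and the vectors $(D,-N\mathbf e_i)$, where $\mathbf e_i$ are the unit vectors. Its index is $eN^{s-1}$, which is prime to $p$. So $\Gamma$ is finite with character group $\mathbb Z^{s+1}/\Lambda$. Raising the last equation of $\Gamma$ to the $N$-th power gives $\lambda^e=1$. Hence $y^L$ has character $\lambda^D$ by \eqref{star}, and so do the other terms of $h$.

The monomial $\mu$ is admissible if and only if $(\delta(\mu\,xyz)-D,m)\in\Lambda$. The coefficient $n$ of $(\varphi-D,b)$ in this vector satisfies \eqref{level}.
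\end{proof}

Put $R=T^\Gamma$ and $X=\Spec R$, and let $\m$ be the maximal ideal of $R$ at the origin. The variety $X$ is normal and Cohen--Macaulay, and it has toric singularities away from $\m$.

\begin{theorem}\label{nonvan}
The variety $X$ has a resolution, and $(R^{d-1}\pi_*\OO_Y)_\m\neq0$ for every resolution $\pi:Y\to X$.
\end{theorem}

\begin{proof}
\emph{Step 1: the first blow-up.} Give $x,y,z$ the weights $N\delta(x)$, $N\delta(y)$, $N\delta(z)$, and give each $w_i$ the weight $D$. The initial form of $h$ is $h_0=\sum w_i^N+f$, of weight $ND$, while $y^L$ has weight $ND+MNe$. Let $Y_1\to X$ be the $\Proj$ of the Rees algebra of the induced filtration on $R$. It is an isomorphism away from $\m$.

The extended Rees algebra of $T$ is
$$k[t,x,y,z,w]/(h_0+t^{MNe}y^L).$$
Let $V$ be its spectrum with the locus $x=y=z=w_1=\cdots=w_s=0$ removed. Then $Y_1=V/(\mathbb G_m\times\Gamma)$, where $\rho\in\mathbb G_m$ acts on $x,y,z,w_i$ through their weights and on $t$ by $\rho^{-1}$. The stabilizers are finite.

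The variety $V$ is smooth where $t\ne0$. On $t=0$ it can be singular only where $h_0$ is singular, that is, on the single orbit
$$t=z=w_1=\cdots=w_s=0,\qquad x^{q+1}+y^q=0.$$
So $Y_1$ has toric singularities outside one point $y_0$, which lies over $\m$.

\emph{Step 2: a chart at $y_0$.} On the open set $xy\ne0$ of $V$, the unit $y/x$ has character $\rho^N\lambda$. Let $\Delta\subset\mathbb G_m\times\Gamma$ be the kernel of this character. It is finite of order prime to $p$. The corresponding open subset of $Y_1$ is $V_0/\Delta$, where $V_0$ is the slice $x=y=u$. Thus $V_0=\Spec k[u^{\pm1},z,t,w]/(h')$ with
$$h'=u^{q^2}(1+u)^q+uz^q+\sum w_i^N+u^Lt^{MNe}.$$
The group $\Delta$ fixes $u$, $z$ and $h'$. It acts on $t$ by $\rho^{-1}$ and on $w_i$ by $\rho^D\zeta_i$. The only singular point of $V_0$ is the fixed point $P_0$ given by $u=-1$ and $z=t=w_i=0$. It lies over $y_0$.

Put $\sigma=u^q(1+u)-z$. Then $\sigma,z,t,w_1,\ldots,w_s$ is a regular system of parameters of the ambient space at $P_0$. Since $q$ is a power of $p$,
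$$h'=\sigma^q+u^{-q}(\sigma+z)z^q+\sum w_i^N+u^Lt^{MNe}.$$

\emph{Step 3: the second blow-up.} Give $\sigma,z,t,w_i$ the weights
\begin{equation}\label{wt}
\frac1q,\qquad\frac1{q+1},\qquad\frac1{MNe},\qquad\frac1N,
\end{equation}
multiplied by a common denominator when integers are needed. The initial form of $h'$ is
$$h_1=\sigma^q-z^{q+1}+\sum w_i^N+(-1)^Lt^{MNe},$$
of weight $1$. The hypersurface $h_1=0$ is smooth outside the origin, because $p\nmid MNe$.

Let $\beta:Y_2\to Y_1$ be the blow-up of the induced filtration at $y_0$. It is an isomorphism outside $y_0$. As in Step 1, over $V_0/\Delta$ it is the quotient by $\mathbb G_m\times\Delta$ of an open subset of the spectrum of the extended Rees algebra. This open subset is smooth, since it has the Cartier divisor $\{h_1=0\}\setminus\{0\}$, which is smooth, with smooth complement $(V_0\setminus P_0)\times\mathbb G_m$. Therefore $Y_2$ has toric singularities everywhere.

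Consider the inverse monomial
$$\eta=\frac1{\sigma\,z\,t^e\,w_1^{b_1}\cdots w_s^{b_s}}.$$
Every term of $h_1$ annihilates $\eta$. So by \eqref{inv} it defines a non-zero class in the top local cohomology of $k[\sigma,z,t,w]/(h_1)$. This class is $\Delta$-invariant, since $\Delta$ acts on $t^ew_1^{b_1}\cdots w_s^{b_s}$ by
$$\rho^{DB-e}\,\zeta_1^{b_1}\cdots\zeta_s^{b_s}=(\rho^N\lambda)^{D-\varphi}=1.$$
Its degree is
$$1-\frac1q-\frac1{q+1}-\frac1{MN}-\frac BN=\frac{(q-1)N-e-D/M}{ND},$$
which is non-negative by \eqref{star}. Lemma \ref{blow} gives $R^{d-1}\beta_*\OO_{Y_2}\ne0$.

\emph{Step 4: conclusion.} For $j>0$ the sheaf $R^j\beta_*\OO_{Y_2}$ is supported at $y_0$. Hence the Leray spectral sequence yields an exact sequence
$$H^{d-1}(Y_2,\OO_{Y_2})\longrightarrow H^0(Y_1,R^{d-1}\beta_*\OO_{Y_2})\longrightarrow H^d(Y_1,\beta_*\OO_{Y_2}).$$
The last group is zero, because $X$ is affine and the fibres of $Y_1\to X$ have dimension at most $d-1$. So $H^{d-1}(Y_2,\OO_{Y_2})_\m\ne0$.

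By (b) there is a resolution $Y\to Y_2$, and $H^{d-1}(Y,\OO_Y)=H^{d-1}(Y_2,\OO_{Y_2})$ by (c). This proves the theorem for one resolution of $X$, and then for all of them by (c).
\end{proof}

\section{The proof of the main result}

We keep the notation of Section 2, and begin with a criterion for $X$ to be $F$-rational. Let $H=H^d_\m(T)$, let $0^*_H$ be the tight closure of zero in $H$, and put $J=\Ann_S(0^*_H)$.

\begin{lemma}\label{J}
$\mathrm{(i)}$ The ideal $J$ contains $z^q$, $y^{L-1}$, all $w_i^{N-1}$, and $x^{q(q+1)}+y^{q^2}$.

\noindent
$\mathrm{(ii)}$ We have $h^{p-1}J\subseteq J^{[p]}$.

\noindent
$\mathrm{(iii)}$ If $J$ contains every admissible monomial, then $X$ is $F$-rational.
\end{lemma}

\begin{proof}
(i) By a theorem of Hochster and Huneke (see \cite{Ho}), the non-zero elements of the Jacobian ideal of an affine domain over $k$ are completely stable test elements. Since $T$ is Cohen--Macaulay, $0^*_H$ is the direct limit of the modules $\mathfrak q^*/\mathfrak q$, where $\mathfrak q$ runs over the ideals generated by powers of a system of parameters at the origin. So the partial derivatives of $h$ lie in $J$. The last element lies in $J$ because $h\in J$.

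(ii) Use the identification \eqref{inv}. If $\eta\in0^*_H$, then $h^{p-1}F(\eta)\in0^*_H$. Hence $h^{p-1}J$ is contained in $\Ann F(\eta)=(\Ann\eta)^{[p]}$. Now intersect over all $\eta$, using that $S$ is free over $S^p$.

(iii) Only the point $\m$ needs attention. We have $H^d_\m(R)=H^\Gamma$, and the tight closure of zero in this $R$-module is contained in $(0^*_H)^\Gamma$. Suppose that $\eta$ is a non-zero element of $(0^*_H)^\Gamma$. Choose an inverse monomial $1/(\mu\,xyz\,w_1\cdots w_s)$ that occurs in $\eta$. The invariance of the class says that $\mu$ is admissible. On the other hand $\mu\eta\neq0$, so $\mu\notin J$. This is a contradiction.
\end{proof}

\begin{lemma}\label{digit}
Suppose that $y^{a_0}w_1^{a_1}\cdots w_s^{a_s}\in J$. If $\kappa_0,\ldots,\kappa_s$ are non-negative integers with sum $p-1$, then
$$y^{\lfloor(a_0+\kappa_0L)/p\rfloor}\prod_{i=1}^s w_i^{\lfloor(a_i+\kappa_iN)/p\rfloor}\in J.$$
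\end{lemma}

\begin{proof}
The ideal $J^{[p]}$ is stable under all derivations of $S$. In particular it is a sum of simultaneous eigenspaces of the operators $y\partial_y$ and $w_i\partial_{w_i}$. These operators kill $f$. Since $p\nmid NL$, the terms in the multinomial expansion of
$$\Big(y^L+\sum w_i^N+f\Big)^{p-1}\,y^{a_0}\prod w_i^{a_i}$$
lie in distinct eigenspaces. Their coefficients are non-zero, and their sum is in $J^{[p]}$ by Lemma \ref{J}(ii). Therefore $y^{a_0+\kappa_0L}\prod w_i^{a_i+\kappa_iN}\in J^{[p]}$.

By differentiating, we lower each exponent to the nearest multiple of $p$. This shows that the $p$-th power of the monomial in the statement lies in $J^{[p]}$. Since Frobenius is faithfully flat on $S$, the monomial lies in $J$.
\end{proof}

\begin{corollary}\label{mon}
$\mathrm{(i)}$ A monomial $\mu$ belongs to $J$ if $m_i>N/2$ for three different indices $i$.

\noindent
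$\mathrm{(ii)}$ For all $i$ and all $\nu\geq0$ we have $w_i^{\lfloor N/p^\nu\rfloor}\,y^{\lfloor(1-p^{-\nu})L\rfloor}\in J$.
\end{corollary}

\begin{proof}
(i) Say the indices are $1,2,3$. Since $3\lfloor p/2\rfloor\ge p$, we can write $p=c_1+c_2+c_3$ with integers $0\le c_i\le p/2$ and $c_1\ge1$. Apply Lemma \ref{digit} to $w_1^{N-1}$ with $(\kappa_1,\kappa_2,\kappa_3)=(c_1-1,c_2,c_3)$. We get a monomial of $J$ in $w_1,w_2,w_3$ with all exponents at most $\lfloor N/2\rfloor$. It divides $\mu$.

(ii) Start from $w_i^N\in J$ and apply Lemma \ref{digit} $\nu$ times with $\kappa_0=p-1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}}(i). We first choose the parameters. Let $q$ be the least power of $p$ with $q\ge4$. Then $2\varphi<D$. Take
$$N=(q+1)^7,\qquad M=1,$$
and let $B$ be the largest integer for which $e=DB-(D-\varphi)N$ is at most $(q-1)N-D$. Then
$$e>(q-1)N-2D>D,\qquad N/2<B<N.$$
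The integer $e$ is divisible by $q+1$ and prime to $p$. So $L=q^2+e/(q+1)$ is an integer prime to $p$, and \eqref{star} holds. Since $N\geq625(q+1)^3$, we have
\begin{equation}\label{Lbig}
L>\tfrac35N-q^2>336\,q^3.
\end{equation}

Let $r$ be the largest integer with $3(2^{r+1}-1)\le B$. Then
$$2^r>B/12>N/24,\qquad 0\le B-3(2^{r+1}-1)<6\cdot2^r.$$
Let the list $b_1,\ldots,b_s$ consist of three copies of each of $1,2,4,\ldots,2^r$, together with at most six further integers in $[1,2^r]$ which bring the sum to $B$. Then
$$d=s+2\le3r+11\le21\log_2(q+1)+11.$$

By Theorem \ref{nonvan} and Lemma \ref{J}(iii), it remains to show that every admissible monomial $\mu$ lies in $J$. By Lemma \ref{J}(i) we may assume that $m_i<N$ for all $i$ and that $z^q\nmid\mu$. Let $n$ be as in Lemma \ref{adm}, and write $n=a+Nn'$ with $1\le a\le N$. Then $m_i$ is the least positive residue of $ab_i$ modulo $N$.

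\emph{Case 1: $2^ra>N/2$.} Let $j\ge0$ be least with $2^ja>N/2$. Then $j\le r$ and $2^ja\le N$. For three indices $i$ we have $b_i=2^j$, and hence $m_i=2^ja>N/2$. So $\mu\in J$ by Corollary \ref{mon}(i).

\emph{Case 2: $2^ra\le N/2$.} Then $a\le11$, and $m_i=ab_i$ for all $i$. Equation \eqref{level} becomes
\begin{equation}\label{deg}
\delta(\mu\,xyz)=D-a(D-\varphi)+n'e.
\end{equation}
Suppose that $n'\le0$. If $a\ge2$, the right side is at most $2\varphi-D<0$. If $a=1$ and $n'<0$, it is at most $\varphi-e<0$. If $a=1$ and $n'=0$, it equals $\varphi$, contrary to \eqref{gap}. Therefore $n'\ge1$. As $\delta(xyz)\le D$, equation \eqref{deg} gives $\delta(\mu)\ge e-11D$.

Modulo $J$ we may replace $x^{q(q+1)}$ by $-y^{q^2}$. This changes neither $\delta(\mu)$ nor the $m_i$. So we may assume that the part of $\mu$ in $x,y,z$ is $x^iy^jz^l$ with $i<q(q+1)$ and $l<q$. Then $\delta(x^iz^l)<2D$, so $(q+1)j>e-13D$. In other words,
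$$j>L-14q^2.$$
Moreover, $\mu$ is divisible by $w^{2^r-1}$, where $w$ is a variable $w_i$ with $b_i=2^r$.

Let $\nu$ be least with $p^\nu\ge24$, so that $p^\nu<24q$. By the choice of $r$ and by \eqref{Lbig},
$$\lfloor N/p^\nu\rfloor\le2^r-1,\qquad (1-p^{-\nu})L\le L-14q^2.$$
Thus $\mu$ is a multiple of a monomial from Corollary \ref{mon}(ii), and $\mu\in J$. \hfill$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{main}}(ii). Take $q=2$, so that $D=12$, $\varphi=11$, and $x,y,z$ have degrees $2,3,5$. Take
$$s=1,\qquad b_1=1,\qquad N=9,\qquad M=3,\qquad L=7.$$
Then $e=3$ and \eqref{star} holds. The group $\Gamma$ is $\{(\lambda,\lambda)\mid\lambda^3=1\}$, so the variety $X$ of Section 2 is the one in the statement. The fixed points of $\Gamma$ on $\Spec T$ are given by $x=z=w=y^4+y^7=0$. Hence $X$ has isolated singularities.

By Theorem \ref{nonvan}, it remains to prove that $\pi_*\omega_Y=\omega_X$. By (c), it suffices to show that every section of $\omega_X$ is regular on $Y_2$. The polynomials $h_0$ and $h_1$ are irreducible, so there are just two exceptional divisors to consider, one for each blow-up.

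The module $\omega_X=(\omega_T)^\Gamma$ is spanned by the forms
$$\theta=\mu\,\frac{dx\,dy\,dz\,dw}{dh},\qquad \mu\text{ admissible}.$$
Write $m=m_1$. Admissibility means that $\delta(\mu)+m\equiv2\pmod3$, and \eqref{level} gives $n=3\delta(\mu)+4m-6$. If $m\geq2$, then $n\ge2$. If $m=1$, then $\delta(\mu)\ge4$, since no monomial has degree $1$; so $n\ge10$. In both cases
\begin{equation}\label{pos}
n>0,\qquad \frac12+\frac13+\frac m9+\frac n{27}-1>0.
\end{equation}

The map $V_0\to\Spec T$ sends $x,y,z,w$ to $t^{18}u,\,t^{27}u,\,t^{45}z,\,t^{12}w$, and it sends $h$ to $t^{108}h'$. Near $P_0$, the pull-back of $\theta$ is therefore a regular function times
$$t^{3n-1}w^{m-1}\,\frac{d\sigma\,dz\,dt\,dw}{dh'}.$$
This is regular along $t=0$, since $n>0$.

A chart of the second blow-up is a quotient, by a group of odd order, of the variety obtained from the substitution
$$\sigma=\tau^{81},\qquad z=\tau^{54}z',\qquad t=\tau^2t',\qquad w=\tau^{18}w'.$$
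The exponents are the weights \eqref{wt} multiplied by $162$. After this substitution, the form above has order at least $162\,\varepsilon-1$ along $\tau=0$, where $\varepsilon$ is the second quantity in \eqref{pos}. As $162\,\varepsilon$ is a positive integer, the form is regular there too.

Invariant regular forms descend to quotients by groups of order prime to $p$. So $\theta$ is regular along both exceptional divisors. \hfill$\Box$

\section{Some applications}

In this section $X=\Spec R$ is any of the varieties constructed in the proof of Theorem \ref{main}, and $\pi:Y\to X$ is any resolution.

The Grauert--Riemenschneider theorem says that $R^i\pi_*\omega_Y=0$ for $i>0$ in characteristic zero. In characteristic $p$, it is shown in \cite{BKR} that $R^1\pi_*\omega_Y=0$ over Cohen--Macaulay varieties of klt type. That hypothesis cannot be replaced by $F$-rationality.

\begin{corollary}\label{GR}
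We have $R^1\pi_*\omega_Y\neq0$. Thus Grauert--Riemenschneider vanishing fails over an $F$-rational variety in every positive characteristic, and over a pseudo-rational threefold in characteristic two.
\end{corollary}

\begin{proof}
Let $C$ be the cone of $\OO_X\to R\pi_*\OO_Y$. By (c), its cohomology modules $R^i\pi_*\OO_Y$, $1\le i\le d-1$, are supported at $\m$. Apply $R\mathrm{Hom}(-,\omega_X)$ to the resulting triangle. Grothendieck duality and local duality give an exact sequence
$$0\longrightarrow\pi_*\omega_Y\longrightarrow\omega_X\longrightarrow(R^{d-1}\pi_*\OO_Y)^\vee\longrightarrow R^1\pi_*\omega_Y\longrightarrow0,$$
where $(-)^\vee$ is the Matlis dual. The first map is an isomorphism because $X$ is pseudo-rational. Hence $R^1\pi_*\omega_Y\cong(R^{d-1}\pi_*\OO_Y)^\vee\ne0$.
\end{proof}

T. Kawasaki \cite{Ka} proved that every local domain of positive dimension with a dualizing complex has a non-zero ideal with Cohen--Macaulay Rees algebra. E. MacBrough \cite{Mac} has recently constructed Cohen--Macaulay birational models that are also normal. In characteristic zero, Lipman \cite{L} showed that over a rational singularity there is even a Cohen--Macaulay Rees algebra whose $\Proj$ is regular. The analogue for $F$-rational rings is false, and not for lack of a resolution.

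\begin{corollary}\label{rees}
There is no non-zero ideal $I$ of $R_\m$ such that the Rees algebra $R_\m[It]$ is Cohen--Macaulay and $\Proj R_\m[It]$ is regular.
\end{corollary}

\begin{proof}
Suppose that $I$ is such an ideal, and put $Z=\Proj R_\m[It]$. Since $R_\m$ and $R_\m[It]$ are Cohen--Macaulay, $H^i(Z,\OO_Z)=0$ for all $i>0$ by \cite[Theorem 4.1]{L}. The morphism $Z\to\Spec R_\m$ extends to a resolution of an open neighbourhood of $\m$. This contradicts Theorem \ref{nonvan} and (c).
\end{proof}

Two cases of the Question are not settled here. The first is that of $F$-rational varieties of small dimension, in particular threefolds; we claim only pseudo-rationality in Theorem \ref{main}(ii). The second is that of strongly $F$-regular varieties of dimension at least four. By Corollary \ref{GR} and \cite{BKR}, our examples are not of klt type, so they say nothing about that case.

\end{document}
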